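\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\tw}{\widetilde{\omega}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Global stability of steady pluriclosed solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the basin of attraction of a compact steady pluriclosed soliton inside its Aeppli class. With no assumption on the first Chern class, we prove that the basin is open, and that it is the whole class unless some solution of the pluriclosed flow in the class becomes singular in finite time. We then exclude such singularities on manifolds with a suitable exact transverse K\"ahler form. As a consequence, on every Hopf surface which carries a soliton, the flow exists for all time from arbitrary initial data and converges exponentially, modulo biholomorphisms, to a soliton. The same holds in the Aeppli class of any Bismut--Hermitian--Einstein threefold with $b_2=0$.
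\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,J)$ is a compact connected complex manifold of dimension $n$. A Hermitian metric $\omega$ with $\partial\db\omega=0$ is called pluriclosed. The pluriclosed flow of Streets and Tian \cite{ST10} deforms such a metric by its Bismut Ricci form,
\begin{align}\label{PCF}
\frac{\partial}{\partial t}\omega=-\rho_B^{1,1}.
\end{align}
Up to diffeomorphisms this is the generalized Ricci flow of the pair $(g,H)$, where $H=-d^c\omega$. Hence the lowest eigenvalue $\lambda$ of $-4\Delta+R-\frac1{12}|H|^2$ is nondecreasing along \eqref{PCF}, see \cite{ST13}. It is constant exactly on the \emph{steady pluriclosed solitons}, which are the pluriclosed metrics satisfying
\begin{align}\label{sol}
\Rc-\frac14H^2+\nabla^2f=0,\qquad d^*H+i_{\nabla f}H=0
\end{align}
for some function $f$. Examples include the Bismut--Hermitian--Einstein metrics, defined by $\rho_B=0$, and the solitons on Hopf surfaces constructed in \cite{St19,SU21}.

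Fix a soliton $\omega_E$, with Lee form $\theta_E$. The vector field $V=\frac12(\theta_E^\sharp-\nabla f)$ is holomorphic, and we write $\varphi_t$ for its flow. Let $\mathcal K$ be the convex set of pluriclosed metrics in the Aeppli class $[\omega_E]\in H^{1,1}_A$. Let $\mathbf G$ be the group of biholomorphisms which preserve $V$ and $[\omega_E]$. We use the following terms.
\begin{enumerate}
\item \textbf{Attracted:} A metric $\omega_0\in\mathcal K$ is \emph{attracted} to $\omega_E$ if the solution $\omega_t$ of \eqref{PCF} starting at $\omega_0$ exists for all $t\geq0$, and there is $\psi\in\mathbf G$ such that $\varphi_t^*\omega_t\to\psi^*\omega_E$ exponentially fast in every $C^m$ norm.
\item \textbf{Dynamically stable:} The soliton is \emph{dynamically stable} if every $\omega_0\in\mathcal K$ close to $\omega_E$ is attracted to it, with $\varphi_t^*\omega_t$ close to $\omega_E$ for all time.
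\item \textbf{Globally stable:} The soliton is \emph{globally stable} if every $\omega_0\in\mathcal K$ is attracted to it.
\end{enumerate}

Lee \cite{Lee} proved dynamical stability when $c_1=0\in H^{1,1}_A$, with a family of Courant algebroid automorphisms in place of $\varphi_t$. Garcia-Fernandez, Jordan and Streets \cite{GFJS} asked whether the flow always converges to a Bismut--Hermitian--Einstein metric when one exists. They proved global convergence on Bismut-flat backgrounds; see also \cite{Ba,La}. Very recently Streets \cite{St26} proved the Streets--Tian existence conjecture on K\"ahler manifolds, together with the global stability of K\"ahler Calabi--Yau metrics. For the non-static solitons on Hopf surfaces, convergence is known for generalized K\"ahler initial data with maximal symmetry \cite{SU21}. To our knowledge, global stability has not been proved for any soliton that is neither Bismut-flat nor K\"ahler.

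Our goal is to pass from Lee's local theorem to a global one. As a first step we remove the hypothesis on $c_1$ and make the gauge explicit.

\begin{theorem}\label{T1}
Every compact steady pluriclosed soliton is dynamically stable.
\end{theorem}

The second result says that nothing can go wrong at infinite time.

\begin{theorem}\label{T2}
Let $\omega_E$ be a compact steady pluriclosed soliton and let $\omega_0\in\mathcal K$. Suppose that the pluriclosed flow starting at $(1-s)\omega_E+s\omega_0$ exists for all time, for each $s\in[0,1]$. Then $\omega_0$ is attracted to $\omega_E$. In particular, $\omega_E$ is globally stable if and only if no solution starting in $\mathcal K$ becomes singular in finite time.
\end{theorem}

The class $[\omega_E]-tc_1=[\varphi_{-t}^*\omega_E]$ contains a metric for every $t$. So the existence conjecture of Streets and Tian \cite[Conjecture 5.2]{ST13} predicts that there are no such singularities, and by Theorem \ref{T2} it implies the global stability of all compact steady solitons.

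We prove this prediction for the manifolds which we call \emph{transversally exact} (Definition \ref{TE}). The model is a holomorphic principal torus bundle over a K\"ahler manifold whose K\"ahler form becomes exact on the total space. No fibration, curvature condition or symmetry of the metrics is required.

\begin{theorem}\label{T3}
On a transversally exact manifold, the maximal existence time of the pluriclosed flow depends only on the Aeppli class of the initial metric. Consequently, every steady pluriclosed soliton on such a manifold is globally stable.
\end{theorem}

By \cite{St19,ZZ}, the non-K\"ahler compact surfaces which carry a steady soliton are the Hopf surfaces finitely covered by some
\begin{align*}
M_{\alpha\beta}=(\mathbb C^2\setminus\{0\})/\langle(z_1,z_2)\mapsto(\alpha z_1,\beta z_2)\rangle,\qquad 0<|\alpha|\leq|\beta|<1.
\end{align*}
On these we obtain the behavior expected in Streets' geometrization program \cite{St20}, with no restriction on the initial data.

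\begin{corollary}\label{C1}
Let $\omega_E$ be a steady pluriclosed soliton on a non-K\"ahler compact complex surface. Then every pluriclosed metric on the surface is attracted to $c\,\omega_E$ for some constant $c>0$.
\end{corollary}

The case $|\alpha|=|\beta|$ is Bismut-flat, and there convergence is due to \cite{GFJS}. Together with \cite{St26}, Corollary \ref{C1} settles the stability problem for steady solitons in complex dimension two. In dimension three we have the following.

\begin{corollary}\label{C2}
Let $\omega_E$ be a Bismut--Hermitian--Einstein metric on a compact threefold with $b_2=0$. For every pluriclosed metric in $[\omega_E]$, the solution of \eqref{PCF} exists for all time and converges exponentially to $\psi^*\omega_E$ for some biholomorphism $\psi$.
\end{corollary}

This applies to the examples on $S^3\times S^3$ found in \cite{ALL,PR}, which are not Bismut-flat. Global stability also implies that the soliton is unique in its class up to biholomorphism, and that it is a global maximum of $\lambda$ there (Corollary \ref{C3}).

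We do not prove the global stability of every soliton. If $M$ is not transversally exact, for example if it is the product of a Hopf surface and a K3 surface, then Theorems \ref{T1} and \ref{T2} apply but we cannot exclude finite time singularities.

The proofs of the three theorems do not use $\lambda$. They rest on a contraction property of the flow (Theorem \ref{contr}): a variation of the form $(dA)^{1,1}$ keeps this form along any solution, and $\sup|A|$ does not increase. Some of the ingredients have precedents. The equation for $A$ is a parabolic counterpart of the commutator formulas at a soliton in \cite[Section 3]{Lee}. Bochner formulas of the type \eqref{B1} appear in \cite{KS} for differentials of functions and in \cite{St26} for a $(1,0)$-form potential on a K\"ahler background. The continuity method along a path of initial metrics was used for the K\"ahler--Ricci flow by Tian and Zhu \cite{TZ}, who obtain closedness from Perelman's entropy. The maximum principle in Proposition \ref{LY} is modelled on Perelman's scalar curvature estimate \cite{SeT}.

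The paper is organized as follows. Section 2 fixes notation and recalls the regularity theory. Section 3 studies the linearized flow. Theorem \ref{T1} is proved in Section 4 and Theorem \ref{T2} in Section 5. Section 6 contains the proofs of Theorem \ref{T3} and of the two corollaries.

\section{Preliminary}

\subsection{Notation}
Latin indices refer to a real orthonormal frame and Greek indices to holomorphic coordinates. The constant $C$ may change from line to line.
\begin{itemize}
\item We write $\omega=g(J\cdot,\cdot)=\ii g_{\alpha\bar\beta}dz^\alpha\wedge d\bar z^\beta$ and $d^c=\ii(\db-\partial)$. On $1$-forms $JA=-A\circ J$, so that $Jdu=d^cu$. For a $2$-form $\zeta$ we set $\tr_\omega\zeta=-\ii g^{\alpha\bar\beta}\zeta_{\alpha\bar\beta}$.
\item The torsion and the Lee form $\theta$ are given by
\begin{align*}
T_{\alpha\beta\bar\mu}=\partial_\alpha g_{\beta\bar\mu}-\partial_\beta g_{\alpha\bar\mu}=-H_{\alpha\beta\bar\mu},\qquad \theta_\alpha=g^{\beta\bar\mu}T_{\alpha\beta\bar\mu}.
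\end{align*}
We put $H^2_{kl}=H_{ijk}H_{ijl}$, $(H\lrcorner\zeta)_k=\frac12H_{ijk}\zeta_{ij}$ and $d_\theta^*=d^*+i_{\theta^\sharp}$.
\item The Bismut connections act on $1$-forms by $\nabla^\pm_iA_j=\nabla_iA_j\mp\frac12H_{ijk}A_k$, where $\nabla$ is the Levi-Civita connection. One has $\nabla^+J=0$.
\item On functions $\Delta=2g^{\alpha\bar\beta}\partial_\alpha\partial_{\bar\beta}+\theta^\sharp$. The heat operator of a family of metrics is
\begin{align*}
\Box=\partial_t-g^{\alpha\bar\beta}\partial_\alpha\partial_{\bar\beta}=\partial_t+\tfrac12\theta^\sharp-\tfrac12\Delta.
\end{align*}
\end{itemize}
We use two standard formulas from \cite[Chapters 8 and 9]{GRF}. First, in a holomorphic chart,
\begin{align}\label{a}
\rho_B=d\,\mathsf a(\omega),\qquad \mathsf a(\omega)=J\theta-\tfrac12d^c\log\det(g_{\alpha\bar\beta}).
\end{align}
The difference $\mathsf a(\omega)-\mathsf a(\omega')$ is a globally defined $1$-form. Second, along \eqref{PCF},
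\begin{align}\label{GRF}
\big(\partial_t+\tfrac12\mathcal L_{\theta^\sharp}\big)g=-\Rc+\tfrac14H^2.
\end{align}

\subsection{Solitons and the modified flow}
Set
\begin{align*}
\mathcal A=\{(dA)^{1,1}: A\text{ is a smooth real $1$-form}\}.
\end{align*}
The real Aeppli group $H^{1,1}_A$ is the quotient of the real $\partial\db$-closed $(1,1)$-forms by $\mathcal A$. It is finite dimensional, so $\mathcal A$ is closed in the $C^\infty$ topology. By the open mapping theorem there are $k\geq2$ and $C$ such that every $\phi\in\mathcal A$ can be written as
\begin{align}\label{prim}
\phi=(dA)^{1,1}\quad\text{with}\quad\|A\|_{C^0}\leq C\|\phi\|_{C^k}.
\end{align}
We fix this $k$ and write $\|\cdot\|$ for the $C^{k,1/2}$ norm.

\begin{proposition}[\cite{SU22}, Proposition 4.1]
If $\omega_E$ is a steady pluriclosed soliton, then $\mathcal L_VJ=0$ and $\mathcal L_V\omega_E=\rho_B^{1,1}(\omega_E)$.
\end{proposition}

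Thus $\varphi_{-t}^*\omega_E$ solves \eqref{PCF}. For any solution $\omega_t$, the metrics $\tw_t=\varphi_t^*\omega_t$ solve the \emph{modified flow}
\begin{align}\label{MF}
\partial_t\tw=P(\tw),\qquad P(\omega)=-\rho_B^{1,1}(\omega)+\mathcal L_V\omega.
\end{align}
This equation is autonomous and $\mathbf G$-equivariant, and $\omega_E$ is a fixed point. By \eqref{a}, the Aeppli class of the difference of two solutions of \eqref{PCF} is constant in time. Comparing with $\varphi_{-t}^*\omega_E$, we see that \eqref{MF} preserves $\mathcal K$, whatever $c_1$ is. Moreover, if $\omega=\omega_E+(dA)^{1,1}$, then
\begin{align}\label{vel}
P(\omega)=(dW)^{1,1},\qquad W=\mathsf a(\omega_E)-\mathsf a(\omega)+\mathcal L_VA.
\end{align}

\subsection{Regularity}
By \cite{ST10}, on pluriclosed metrics $-\rho_B^{1,1}$ agrees with an operator $\mathcal E$ which is defined on all Hermitian metrics and has the local form
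\begin{align}\label{ell}
\mathcal E(\omega)=g^{\alpha\bar\beta}\partial_\alpha\partial_{\bar\beta}\,\omega+g^{-1}*g^{-1}*\partial g*\db g.
\end{align}
So \eqref{PCF} and \eqref{MF} are strictly parabolic systems. If a solution exists on $[0,\tau]$, then so do the solutions with nearby initial data, and they depend smoothly on the data. We also need the following extension criterion, which is a consequence of the estimates in \cite{GFJS,JS}.

\begin{proposition}\label{ext}
Let $\omega_t$ solve \eqref{PCF} on $[0,\tau)$ with $\tau<\infty$, and let $h$ be a fixed Hermitian metric. Suppose that there is a bounded smooth function $U$ on $M\times[0,\tau)$ with $\Box U\geq\tr_\omega h$. Then the solution extends smoothly past $\tau$.
\end{proposition}

\begin{proof}
We use two results from \cite[Sections 3 and 5]{GFJS}; see also \cite{JS}. First, the solution determines Hermitian metrics $G_t$ on a fixed holomorphic vector bundle $\mathcal Q$, an extension of $T^{1,0}M$ by its dual. They have constant determinant and satisfy $G^{-1}\partial_tG=-\ii\tr_\omega F_G$, where $F_G$ is the Chern curvature. Second, if $G_t$ is uniformly equivalent to $G_0$ on $[0,\tau)$, then $\omega_t$ is uniformly equivalent to $\omega_0$ and bounded in every $C^m$, so that the flow extends.

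The identity $(\mathcal Q,G_t)\to(\mathcal Q,G_0)$ is a holomorphic section with squared norm $\tr_{G}G_0$. In the Bochner inequality for the logarithm of this norm, the term containing $F_G$ is cancelled by the time derivative. Hence
\begin{align*}
\Box\log\tr_GG_0\leq|\tr_\omega F_{G_0}|_{G_0}\leq C\tr_\omega h.
\end{align*}
The maximum principle for $\log\tr_GG_0-CU$ bounds $\tr_GG_0$. Since $\det G_t=\det G_0$, the metrics $G_t$ are uniformly equivalent to $G_0$.
\end{proof}

\section{The linearized flow}

\subsection{Variation of the Bismut Ricci form}
Given a pluriclosed metric, define operators on $2$-forms $\zeta$ and $1$-forms $A$ by
\begin{align}
D^\pm\zeta&=\tfrac12\big(d_\theta^*\zeta\mp H\lrcorner\zeta\big),\nonumber\\
L^\pm A&=-D^\pm dA-\tfrac12dd_\theta^*A=-\tfrac12(dd^*+d^*d)A-\tfrac12\mathcal L_{\theta^\sharp}A\pm\tfrac12H\lrcorner dA.\label{L}
\end{align}

\begin{lemma}\label{var}
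Let $\zeta$ be a closed real $2$-form.
\begin{enumerate}
\item The derivative of $\mathsf a(\omega)$ in the direction $\zeta^{1,1}$ is $D^-\zeta$.
\item If $\zeta$ has type $(1,1)$, then $D^+\zeta=-\frac12d^c\tr_\omega\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $a,b,c$ run over all barred and unbarred coordinate indices. We have $-g^{ab}\Gamma_{ab}^c=\Delta z^c=\theta^c$, and therefore
\begin{align*}
(d^*_\theta\zeta)_\alpha&=g^{ab}\big(\partial_a\zeta_{\alpha b}-\Gamma_{a\alpha}^c\zeta_{cb}\big)=g^{ab}\partial_a\zeta_{\alpha b}-\zeta^{ca}\partial_ag_{\alpha c}\\
&=g^{\beta\bar\mu}\big(\partial_{\bar\mu}\zeta_{\alpha\beta}+\partial_\beta\zeta_{\alpha\bar\mu}\big)-\zeta^{\bar\mu\beta}\partial_\beta g_{\alpha\bar\mu}-\zeta^{\bar\mu\bar\nu}\partial_{\bar\nu}g_{\alpha\bar\mu}.
\end{align*}
From $H_{\alpha\beta\bar\mu}=-T_{\alpha\beta\bar\mu}$ and its conjugate we get
\begin{align*}
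(H\lrcorner\zeta)_\alpha=\zeta^{\bar\mu\beta}T_{\alpha\beta\bar\mu}+\zeta^{\bar\mu\bar\nu}\partial_{\bar\nu}g_{\alpha\bar\mu}.
\end{align*}
Adding the two formulas gives
\begin{align}\label{Dm}
2(D^-\zeta)_\alpha=g^{\beta\bar\mu}\big(\partial_{\bar\mu}\zeta_{\alpha\beta}+\partial_\beta\zeta_{\alpha\bar\mu}\big)+\zeta^{\bar\mu\beta}\big(T_{\alpha\beta\bar\mu}-\partial_\beta g_{\alpha\bar\mu}\big).
\end{align}
On the other hand, \eqref{a} reads $2\mathsf a_\alpha=-\ii g^{\beta\bar\mu}(T_{\alpha\beta\bar\mu}-\partial_\beta g_{\alpha\bar\mu})$. In the direction $\zeta^{1,1}$ we have
\begin{align}\label{dots}
\dot g_{\alpha\bar\mu}=-\ii\zeta_{\alpha\bar\mu},\qquad (g^{\beta\bar\mu})^{\textstyle\cdot}=\ii\zeta^{\bar\mu\beta},\qquad\dot T_{\alpha\beta\bar\mu}=\ii\partial_{\bar\mu}\zeta_{\alpha\beta},
\end{align}
where the last identity uses $d\zeta=0$. So $2\dot{\mathsf a}_\alpha$ is the right side of \eqref{Dm}, which proves (1).

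If $\zeta$ has type $(1,1)$, then $\partial_\beta\zeta_{\alpha\bar\mu}=\partial_\alpha\zeta_{\beta\bar\mu}$. Subtracting the first two formulas now gives
\begin{align*}
2(D^+\zeta)_\alpha=g^{\beta\bar\mu}\partial_\alpha\zeta_{\beta\bar\mu}-\zeta^{\bar\mu\beta}\partial_\alpha g_{\beta\bar\mu}=\partial_\alpha\big(g^{\beta\bar\mu}\zeta_{\beta\bar\mu}\big)=-(d^c\tr_\omega\zeta)_\alpha,
\end{align*}
which is (2).
\end{proof}

\subsection{Bochner formulas}

\begin{lemma}\label{Boch}
Let $\omega_t$ solve \eqref{PCF}. If $\partial_tA=L^\pm A$, then
\begin{align}\label{B1}
\Box|A|^2=-|\nabla^\pm A|^2.
\end{align}
If $\partial_tA=L^-A$ and $\partial_tB=L^+B$, then
\begin{align}\label{B2}
\Box\langle A,B\rangle=-\nabla_i^-A_j\nabla_j^+B_i-\tfrac12(dA)_{ij}(dB)_{ij}.
\end{align}
\end{lemma}

\begin{proof}
Let $\partial_tA=L^\epsilon A$ and $\partial_tB=L^{\epsilon'}B$, with signs $\epsilon,\epsilon'$. By \eqref{L} and the Weitzenb\"ock formula,
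\begin{align*}
\big(\partial_t+\tfrac12\mathcal L_{\theta^\sharp}\big)A_k=\tfrac12\Delta A_k-\tfrac12\Rc_{kl}A_l+\tfrac\epsilon2H_{ijk}\nabla_iA_j,
\end{align*}
and similarly for $B$. When this is combined with \eqref{GRF} the Ricci terms cancel, and
\begin{align*}
\Box\langle A,B\rangle=-\nabla_iA_j\nabla_iB_j-\tfrac14H^2(A,B)+\tfrac\epsilon2H_{ijk}\nabla_iA_jB_k+\tfrac{\epsilon'}2H_{ijk}\nabla_iB_jA_k.
\end{align*}
For $B=A$ and $\epsilon'=\epsilon$ the right side is $-|\nabla^\epsilon A|^2$. For $\epsilon=-1$ and $\epsilon'=1$, we obtain \eqref{B2} by comparing with
\begin{align*}
\nabla_i^-A_j\nabla_j^+B_i&=\nabla_iA_j\nabla_jB_i+\tfrac14H^2(A,B)+\tfrac12H_{ijk}\nabla_iA_jB_k-\tfrac12H_{ijk}\nabla_iB_jA_k,\\
\tfrac12(dA)_{ij}(dB)_{ij}&=\nabla_iA_j\nabla_iB_j-\nabla_iA_j\nabla_jB_i.\qedhere
\end{align*}
\end{proof}

\subsection{The contraction property}

\begin{theorem}\label{contr}
Let $\omega_t^s$, $t\in[0,\tau]$, be a smooth one-parameter family of solutions of \eqref{PCF}. Fix $s$ and suppose that $\partial_s\omega_0^s=(dA_0)^{1,1}$. Let $A_t$ solve $\partial_tA=L^-A$ along $\omega_t^s$, with initial value $A_0$. Then
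\begin{align}\label{con}
\partial_s\omega_t^s=(dA_t)^{1,1}\qquad\text{and}\qquad\sup_M|A_t|_{g_t^s}\leq\sup_M|A_0|_{g_0^s}.
\end{align}
For a family of solutions of \eqref{MF}, the same holds with $\partial_tA=L^-A+\mathcal L_VA$.
\end{theorem}

\begin{proof}
We have $\partial_t(dA)^{1,1}=-(dD^-dA)^{1,1}$. By Lemma \ref{var}(1), this is the derivative of $-\rho_B^{1,1}$ in the direction $(dA)^{1,1}$. In $\partial\db$-closed directions, that derivative agrees with the derivative of $\mathcal E$. Thus $(dA)^{1,1}$ and $\partial_s\omega$ solve the same linear strictly parabolic system with the same initial value, so they coincide. The inequality follows from \eqref{B1} and the maximum principle. The last statement follows by pulling back by $\varphi_t$.
\end{proof}

Applying this to the family of time translates of one solution, we get a bound for its velocity.

\begin{corollary}\label{velb}
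Let $\tw_t$ solve \eqref{MF} with $P(\tw_0)=(dW_0)^{1,1}$. Then $P(\tw_t)=(dW_t)^{1,1}$ for $1$-forms $W_t$ with $\sup_M|W_t|_{\widetilde g_t}\leq\sup_M|W_0|_{\widetilde g_0}$.
\end{corollary}

\section{Local stability}

In this section all operators and norms are those of the soliton $\omega_E$.

\subsection{Infinitesimal deformations}
Let $\mathcal P$ be the linearization of $\mathcal E+\mathcal L_V$ at $\omega_E$. It is elliptic, and on $\partial\db$-closed forms it is the linearization of $P$. Theorem \ref{contr} gives
\begin{align}\label{semi}
e^{t\mathcal P}(dA)^{1,1}=(de^{tL_f}A)^{1,1},\qquad L_f=L^-+\mathcal L_V.
\end{align}
By \eqref{L} and the two equations \eqref{sol},
\begin{align*}
2(L_fA)_k=\Delta A_k-\nabla_if\nabla_iA_k-H_{ijk}\nabla_iA_j-\tfrac14H^2_{kl}A_l=-\big((\nabla^-)^{*_f}\nabla^-A\big)_k,
\end{align*}
where $*_f$ denotes the adjoint with respect to $e^{-f}dV_g$. So $L_f$ is elliptic, self-adjoint and nonpositive, and its kernel consists of the $\nabla^-$-parallel $1$-forms. The next lemma shows that the corresponding deformations of $\omega_E$ are integrated by biholomorphisms.

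\begin{lemma}\label{ker}
Let $X$ be a vector field with $\nabla^-X=0$. Then the flow of $JX$ lies in $\mathbf G$, and
\begin{align*}
\mathcal L_{JX}\omega_E=-2(dX^\flat)^{1,1}.
\end{align*}
\end{lemma}

\begin{proof}
For any $Y$ we have $[X,Y]=\nabla_X^+Y-\nabla_Y^-X=\nabla^+_XY$. Hence $\mathcal L_X=\nabla_X^+$ on tensors, and $X$ preserves $g$ and $J$. It therefore preserves $\theta$ and $H$. It also preserves $df$, which is determined by $(g,H)$ through \eqref{sol}. So $[X,V]=0$. It follows that $JX$ is holomorphic and $[JX,V]=J[X,V]=0$.

The condition $\nabla^-X=0$ gives $dX^\flat=-i_XH$. Since $H=\ii(\partial-\db)\omega_E$, we also have $(i_{JX}d\omega_E)^{1,1}=(i_XH)^{1,1}$. The form $\mathcal L_{JX}\omega_E$ has type $(1,1)$, so Cartan's formula gives
\begin{align*}
\mathcal L_{JX}\omega_E=\big(-dX^\flat+i_{JX}d\omega_E\big)^{1,1}=-2(dX^\flat)^{1,1}.
\end{align*}
Integrating this along the flow of $JX$ shows that the flow preserves $[\omega_E]$.
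\end{proof}

\subsection{Dynamical stability}
The following is the precise form of Theorem \ref{T1}. The proof is the usual iteration in which the reference metric is changed after each time step; compare \cite{Se}.

\begin{theorem}\label{loc}
There are $\epsilon_0>0$ and $C$ such that every $\omega_0\in\mathcal K$ with $\|\omega_0-\omega_E\|\leq\epsilon_0$ is attracted to $\omega_E$, and $\|\tw_t-\omega_E\|\leq C\|\omega_0-\omega_E\|$ for all $t\geq0$.
\end{theorem}

\begin{proof}
Write $\phi=\omega_0-\omega_E=(dA)^{1,1}$ as in \eqref{prim}. Let $X^\flat$ be the orthogonal projection of $A$ to $\ker L_f$, so that $|X|\leq C\|\phi\|$. By \eqref{semi}, the spectral theorem and parabolic smoothing, there is $\tau\geq1$, independent of $\phi$, such that
\begin{align*}
\|e^{\tau\mathcal P}\phi-(dX^\flat)^{1,1}\|\leq\tfrac18\|\phi\|.
\end{align*}
Fix this $\tau$. By the implicit function theorem in parabolic H\"older spaces, if $\epsilon_0$ is small then $\tw_t$ exists on $[0,\tau]$ and
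\begin{align}\label{step}
\sup_{t\leq\tau}\|\tw_t-\omega_E\|\leq C\|\phi\|,\qquad\|\tw_\tau-\omega_E-e^{\tau\mathcal P}\phi\|\leq C\|\phi\|^2.
\end{align}
Let $\sigma_1\in\mathbf G$ be the time one map of $\frac12JX$. By Lemma \ref{ker},
\begin{align*}
\|(\sigma_1^{-1})^*\omega_E-\omega_E-(dX^\flat)^{1,1}\|\leq C\|\phi\|^2.
\end{align*}
For small $\epsilon_0$ the operator $\sigma_1^*$ has norm at most $2$, and so
\begin{align*}
\|\sigma_1^*\tw_\tau-\omega_E\|\leq2\|\tw_\tau-(\sigma_1^{-1})^*\omega_E\|\leq\tfrac14\|\phi\|+C\|\phi\|^2\leq\tfrac12\|\phi\|.
\end{align*}

The metric $\sigma_1^*\tw_\tau$ lies in $\mathcal K$ and \eqref{MF} is $\mathbf G$-equivariant, so we can repeat the argument. We find that the flow exists for all time. We also obtain $\sigma_j\in\mathbf G$ at distance at most $C2^{-j}\|\phi\|$ from the identity, for a left invariant metric on the Lie group $\Aut(M,J)$. By \eqref{step}, the products $\Sigma_j=\sigma_1\circ\dots\circ\sigma_j$ satisfy
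\begin{align*}
\|\Sigma_j^*\tw_t-\omega_E\|\leq C2^{-j}\|\phi\|\qquad\text{for }t\in[j\tau,(j+1)\tau].
\end{align*}
They converge at the same rate to some $\Sigma\in\mathbf G$ within distance $C\|\phi\|$ of the identity. With $\psi=\Sigma^{-1}$ we get
\begin{align*}
\|\tw_t-\psi^*\omega_E\|\leq C2^{-t/\tau}\|\phi\|,\qquad\|\psi^*\omega_E-\omega_E\|\leq C\|\phi\|.
\end{align*}
Finally, Schauder estimates bound every $C^m$ norm of $\tw_t$ for $t\geq1$, and interpolation gives exponential convergence in each of them.
\end{proof}

\begin{remark}
The result of \cite{Lee} is stated for pairs $(g,b)$ with $H=H_E+db$, modulo automorphisms which include the addition of closed $2$-forms to $b$. The form $d^c(\tw_t-\psi^*\omega_E)$ is exact and decays exponentially, so it has an exponentially decaying primitive. Theorem \ref{loc} therefore gives convergence of $b$ in that sense as well.
\end{remark}

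\section{Global stability}

Theorem \ref{contr} keeps neighboring solutions close for all time, but only in a weak norm. In this section we use the velocity bound to improve this to closeness in $C^{k,1/2}$. Function spaces are defined by $\omega_E$, and we fix $p>4n+4$.

\subsection{Some estimates}

\begin{lemma}\label{est}
There is $\delta>0$ with the following property. For each $\Lambda$ there are constants $C_1,C_2$ such that:
\begin{enumerate}
\item If $\omega\in\mathcal K$ satisfies $\|\omega-\omega_E\|_{C^0}\leq\delta$ and $P(\omega)=(dW)^{1,1}$ with $|W|_g\leq\Lambda$, then $\|\omega-\omega_E\|_{W^{1,p}}\leq C_1$.
\item If a solution $\tw_t$ of \eqref{MF} satisfies the hypotheses of (1) for all $t\in[t_0,t_0+1]$, then $\|\tw_{t_0+1}\|_{C^{k+1}}\leq C_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta$ so small that $\frac12\omega_E\leq\omega\leq2\omega_E$, and put $\phi=\omega-\omega_E$. The form $\mathsf a(\omega)$ is linear in the first derivatives of $g$, with coefficients given by $g^{-1}$. Hence $\mathsf a(\omega)-\mathsf a(\omega_E)$ differs from its linearization at $\omega_E$ by a $1$-form $N$ with
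\begin{align*}
|N|\leq C|\phi|\big(|\phi|+|\nabla\phi|\big).
\end{align*}
Since $\phi$ is $\partial\db$-closed, \eqref{a} gives $P(\omega)=\mathcal P\phi-(dN)^{1,1}$. Thus $\mathcal P\phi=(d(W+N))^{1,1}$. The $L^p$ estimate for the elliptic operator $\mathcal P$ yields
\begin{align*}
\|\phi\|_{W^{1,p}}\leq C\big(\|\mathcal P\phi\|_{W^{-1,p}}+\|\phi\|_{L^p}\big)\leq C\big(\Lambda+\delta\|\phi\|_{W^{1,p}}+\delta\big),
\end{align*}
with $C$ depending only on $\omega_E$ and $p$. Choosing $C\delta\leq\frac12$ proves (1).

For (2), work in coordinate charts. By \eqref{ell} and (1), the heat operator of $\tw_t$ applied to each component of $\tw_t$ is bounded in $L^{p/2}$. The coefficients of this operator are within $C\delta$ of those for $\omega_E$. For small $\delta$, the interior parabolic $L^{p/2}$ estimate bounds $\tw$ in $W^{2,1}_{p/2}$ on $M\times[t_0+\frac12,t_0+1]$. Since $p/2>2n+2$, this bounds $\tw$ and its first spatial derivatives in a parabolic H\"older norm. Schauder estimates then give (2).
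\end{proof}

\subsection{The continuity method}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $\omega_0=\omega_E+(dA_0)^{1,1}$. Let $\tw_t^s$ be the solution of \eqref{MF} starting at $\omega_E+s(dA_0)^{1,1}$. By hypothesis it is defined for $(s,t)\in[0,1]\times[0,\infty)$. By Theorem \ref{contr}, Corollary \ref{velb} and \eqref{vel}, there is a constant $\Lambda$ such that for all $s$ and $t$,
\begin{align}\label{unif}
\partial_s\tw_t^s=(dA_t^s)^{1,1},\qquad P(\tw_t^s)=(dW_t^s)^{1,1},\qquad|A_t^s|_{\widetilde g_t^s}+|W_t^s|_{\widetilde g_t^s}\leq\Lambda.
\end{align}
Note that \eqref{unif} remains true, with the same $\Lambda$, if the whole family is pulled back by an element of $\mathbf G$.

Let $S\subset[0,1]$ be the set of $s$ for which $\tw_0^s$ is attracted to $\omega_E$. It contains $0$. By Theorem \ref{loc}, we have $s\in S$ if and only if $\|\psi^*\tw_t^s-\omega_E\|<\epsilon_0$ for some $t\geq0$ and some $\psi\in\mathbf G$. Hence $S$ is open. It remains to show that $s_*\in S$ whenever $s_*>0$ and $[0,s_*)\subset S$.

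We first choose the constants. Let $\delta,C_1,C_2$ be given by Lemma \ref{est}.
\begin{itemize}
\item By interpolation there is $\epsilon\in(0,\delta)$ such that $\|\omega\|_{C^{k+1}}\leq C_2$ and $\|\omega-\omega_E\|_{C^0}\leq\epsilon$ imply $\|\omega-\omega_E\|<\epsilon_0$.
\item The embedding $W^{1,p}\subset C^0$ is compact. So there is $\eta>0$ such that $\|\phi\|_{W^{1,p}}\leq C_1$ and $\|\phi\|_{W^{-1,p}}\leq\eta$ imply $\|\phi\|_{C^0}\leq\epsilon$.
\item There is $C_3$ such that $\|\omega-\omega_E\|_{C^0}\leq\delta$ and $|A|_g\leq\Lambda$ imply $\|(dA)^{1,1}\|_{W^{-1,p}}\leq C_3$.
\end{itemize}
Pick $s_1\in[0,s_*)$ with $C_3(s_*-s_1)\leq\eta/2$. After pulling back the family by an element of $\mathbf G$, we may assume that $\tw_t^{s_1}\to\omega_E$. Put $\phi_t^s=\tw_t^s-\omega_E$, and choose $t_0$ such that
\begin{align*}
\|\phi_t^{s_1}\|_{C^0}\leq\epsilon,\qquad\|\phi_t^{s_1}\|_{W^{-1,p}}\leq\eta/2\qquad\text{for all }t\geq t_0.
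\end{align*}

Fix $t\geq t_0$. Let $s_2\in[s_1,s_*]$ be maximal such that $\|\phi_t^s\|_{C^0}\leq\delta$ for all $s\in[s_1,s_2]$. Lemma \ref{est}(1) and \eqref{unif} give
\begin{align*}
\|\phi_t^{s_2}\|_{W^{1,p}}\leq C_1,\qquad\|\phi_t^{s_2}\|_{W^{-1,p}}\leq\eta/2+C_3(s_2-s_1)\leq\eta.
\end{align*}
Hence $\|\phi_t^{s_2}\|_{C^0}\leq\epsilon<\delta$, which forces $s_2=s_*$.

We have shown that $\|\phi_t^{s_*}\|_{C^0}\leq\epsilon$ for every $t\geq t_0$. By Lemma \ref{est}(2) and the choice of $\epsilon$, it follows that $\|\phi^{s_*}_{t_0+1}\|<\epsilon_0$. Thus $s_*\in S$, and $S=[0,1]$.
\end{proof}

\begin{corollary}\label{C3}
Suppose that $\omega_E$ is globally stable. Then $\lambda(\omega)\leq\lambda(\omega_E)$ for all $\omega\in\mathcal K$. Equality holds if and only if $\omega$ is a steady soliton, and in that case $\omega$ is the pullback of $\omega_E$ by a biholomorphism.
\end{corollary}

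\begin{proof}
Along the flow starting at $\omega$, the functional $\lambda$ is nondecreasing and tends to $\lambda(\omega_E)$. It is constant exactly when $\omega$ is a soliton. In that case $\tw_t=F_t^*\omega$ for biholomorphisms $F_t$. Since $\tw_t\to\psi^*\omega_E$, the maps $F_t$ are uniformly bi-Lipschitz. A subsequence therefore converges smoothly to a biholomorphism $F$ with $F^*\omega=\psi^*\omega_E$.
\end{proof}

For Hopf surfaces, the uniqueness statement was first proved by Zhang and Zhou \cite{ZZ}, by a reduction to ordinary differential equations.

\section{Long time existence}

\subsection{An estimate for exact $(1,1)$-forms}
To apply Proposition \ref{ext} we need bounded supersolutions of the heat equation. They will come from the operator $L^+$.

\begin{lemma}\label{plus}
Let $\omega_t$ solve \eqref{PCF}, and let $\gamma$ be a fixed $(1,0)$-form with $\partial\gamma=0$. Let $w$ be the complex valued solution of
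\begin{align}\label{w}
\Box w=g^{\alpha\bar\beta}\partial_{\bar\beta}\gamma_\alpha,\qquad w|_{t=0}=0.
\end{align}
Then $B=2\re(\gamma+\partial w)$ satisfies $\partial_tB=L^+B$. Moreover, if $\chi=d(\gamma+\bar\gamma)$ and $u=-2\im w$, then
\begin{align}\label{u}
dB=\chi+\ii\partial\db u,\qquad\partial_tu=\tr_\omega dB,\qquad\Box u=\tr_\omega\chi.
\end{align}
\end{lemma}

\begin{proof}
We have $dB=\chi+\partial\db(\bar w-w)=\chi+\ii\partial\db u$, which has type $(1,1)$. Put $q=\partial_tw=g^{\alpha\bar\beta}\partial_{\bar\beta}B_\alpha$. Then
\begin{align*}
\tr_\omega dB=-2\im q,\qquad d_\theta^*B=-g^{\alpha\bar\beta}\big(\partial_{\bar\beta}B_\alpha+\partial_\alpha B_{\bar\beta}\big)=-2\re q.
\end{align*}
The first identity gives \eqref{u}. By Lemma \ref{var}(2), $L^+B=-d^c\im q+d\re q$. The $(1,0)$-part of this real form is $\partial q$, which is also the $(1,0)$-part of $\partial_tB$.
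\end{proof}

The key point is that $u$ depends on the initial metric in a Lipschitz way, with a constant that does not depend on time.

\begin{proposition}\label{LY}
Let $\omega_t^s$ and $A_t$ be as in Theorem \ref{contr}. Let $u$ and $B$ be given by Lemma \ref{plus} along each solution $\omega^s_t$, for one fixed $\gamma$. Then
\begin{align}\label{LYid}
\Box\Big(\pm\partial_su+\tfrac12|A\mp B|^2\Big)=-\tfrac12\sum_{i,j}\big(\nabla_i^-A_j\mp\nabla_j^+B_i\big)^2.
\end{align}
Consequently $|\partial_su|\leq\frac12\sup_M\big(|A_0|_{g_0^s}+|\gamma+\bar\gamma|_{g_0^s}\big)^2$ on $M\times[0,\tau]$.
\end{proposition}

\begin{proof}
Differentiate the equation $\partial_tu=\tr_\omega(\chi+\ii\partial\db u)$ with respect to $s$. Since $\partial_s\omega=(dA)^{1,1}$ and $dB$ has type $(1,1)$, formula \eqref{dots} gives
\begin{align*}
\Box\,\partial_su=-\tfrac12(dA)_{ij}(dB)_{ij}.
\end{align*}
By \eqref{B2}, it follows that $\Box(\partial_su-\langle A,B\rangle)=\nabla_i^-A_j\nabla_j^+B_i$. Multiply by $\pm1$ and add one half of \eqref{B1} for $A$ and for $B$. This is \eqref{LYid}. Since $\partial_su=0$ at $t=0$, the maximum principle gives the bound.
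\end{proof}

\subsection{Transversally exact manifolds}

\begin{defn}\label{TE}
We call $(M,J)$ \emph{transversally exact} if, after passing to a finite unramified cover, there are $\partial$-closed $(1,0)$-forms $\gamma_0,\gamma_1,\dots,\gamma_m$ and a constant $C$ such that:
\begin{enumerate}
\item the exact $(1,1)$-form $\chi=d(\gamma_0+\bar\gamma_0)$ is semipositive;
\item $|\db\gamma_j(X,JX)|\leq C\chi(X,JX)$ for all $X\in TM$ and $1\leq j\leq m$;
\item the form $h=\chi+\ii\sum_{j=1}^m\gamma_j\wedge\bar\gamma_j$ is positive definite.
\end{enumerate}
\end{defn}

This class of manifolds contains the complex tori and is closed under products.

\begin{proof}[Proof of Theorem \ref{T3}]
Existence times do not change under finite covers, so we may assume that the forms $\gamma_j$ live on $M$. Let $\omega^0$ and $\omega^1=\omega^0+(dA_0)^{1,1}$ be pluriclosed metrics. Let $\tau(s)$ be the maximal existence time of the solution $\omega_t^s$ starting at $\omega^0+s(dA_0)^{1,1}$. Fix a finite $\tau<\tau(0)$. By symmetry, it is enough to show that $\tau(s)>\tau$ for all $s\in[0,1]$.

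Suppose not. The condition $\tau(s)>\tau$ is open, so there is a smallest $s_*>0$ with $\tau_*:=\tau(s_*)\leq\tau$. Let $u^s$ be the function given by Lemma \ref{plus} for $\gamma_0$ along $\omega_t^s$. If $t<\tau_*$, then all the solutions with $s\in[0,s_*]$ exist on $[0,t]$. Integrating the bound of Proposition \ref{LY} in $s$ gives
\begin{align*}
|u^{s_*}|\leq\sup_{M\times[0,\tau]}|u^0|+C\qquad\text{on }M\times[0,\tau_*).
\end{align*}

From now on we work along $\omega_t^{s_*}$ and write $u=u^{s_*}$. Thus $u$ is bounded and $\Box u=\tr_\omega\chi\geq0$. For $1\leq j\leq m$, let $w_j$ solve \eqref{w} with $\gamma=\gamma_j$. Taking the trace of condition (2) gives $|\Box w_j|\leq C\tr_\omega\chi$. The maximum principle, applied to $\re(cw_j)-Cu$ for each unit complex number $c$, shows that $|w_j|\leq Cu$. So $w_j$ is bounded, and
\begin{align*}
\Box|w_j|^2\leq2|w_j||\Box w_j|-|\partial w_j|^2\leq C\tr_\omega\chi-|\partial w_j|^2.
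\end{align*}
Here $|\gamma|^2=\tr_\omega(\ii\gamma\wedge\bar\gamma)$ for a $(1,0)$-form $\gamma$. By Lemma \ref{plus} and \eqref{B1}, the norm $|\gamma_j+\partial w_j|$ is bounded as well. Hence
\begin{align*}
\tr_\omega h=\tr_\omega\chi+\sum_{j=1}^m|\gamma_j|^2\leq\tr_\omega\chi+2\sum_{j=1}^m|\partial w_j|^2+C.
\end{align*}
For a large constant $K$, the function
\begin{align*}
U=K(u+t)-2\sum_{j=1}^m|w_j|^2
\end{align*}
is therefore bounded on $M\times[0,\tau_*)$ and satisfies $\Box U\geq\tr_\omega h$. By Proposition \ref{ext} the solution extends past $\tau_*$, which is a contradiction.

If $\omega_E$ is a soliton, then the solution $\varphi_{-t}^*\omega_E$ exists for all time. So does every solution starting in $\mathcal K$, and Theorem \ref{T2} applies.
\end{proof}

\subsection{Hopf surfaces}

\begin{proof}[Proof of Corollary \ref{C1}]
By \cite[Theorem 1.1]{St19} and \cite[Theorem 1.1]{ZZ}, the surface $M$ is finitely covered by some $M_{\alpha\beta}$. By \cite{GO}, $M_{\alpha\beta}$ has a locally conformally K\"ahler metric with parallel Lee form $\vartheta$. After scaling, this metric is $-dJ\vartheta+\vartheta\wedge J\vartheta$, and $-dJ\vartheta\geq0$. Put $\gamma_1=\vartheta^{1,0}$ and $\gamma_0=\ii\gamma_1$. Since $d\vartheta=0$, these forms are $\partial$-closed, and
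\begin{align*}
\chi=-dJ\vartheta=2\ii\,\db\gamma_1,\qquad\vartheta\wedge J\vartheta=2\ii\gamma_1\wedge\bar\gamma_1.
\end{align*}
Hence $M$ is transversally exact.

On a Hopf surface $H^{1,1}_A$ is one dimensional \cite{ADT}. Wedging with $\chi$ and integrating over $M_{\alpha\beta}$ defines a linear functional on $H^{1,1}_A$ which is positive on the class of every pluriclosed metric. So any such metric lies in $[c\,\omega_E]$ for some $c>0$. The metric $c\,\omega_E$ is again a steady soliton, and Theorem \ref{T3} applies to it.
\end{proof}

\subsection{Bismut--Hermitian--Einstein threefolds}

\begin{proof}[Proof of Corollary \ref{C2}]
Since $b_2=0$, the metric $\omega_E$ is not K\"ahler. By \cite[Proposition 2.6]{GFJS}, it is a steady soliton and $V$ is a nonzero Killing field. By \cite{ABLS}, the fields $V$ and $JV$ are $\nabla^+$-parallel, and the Hermitian structure transverse to them is conformally K\"ahler. In particular, there is a closed semipositive $(1,1)$-form $\chi$ whose kernel at each point is spanned by $V$ and $JV$. As $b_2=0$, we can write $\chi=d(\gamma_0+\bar\gamma_0)$ for a $(1,0)$-form $\gamma_0$, and then $\partial\gamma_0=0$.

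Let $\xi=\theta_E-df=2V^\flat$ and $\gamma_1=\xi^{1,0}$. By \eqref{a}, we have $0=\rho_B^{2,0}=-\ii\partial\gamma_1$. So $d\xi$ and $dJ\xi$ have type $(1,1)$. Since $\xi$ and $J\xi$ are $\nabla^+$-parallel,
\begin{align*}
d\xi=2i_VH,\qquad dJ\xi=2i_{JV}H.
\end{align*}
Each of these $(1,1)$-forms is annihilated by one of $V$ and $JV$, hence by both. Therefore $\db\gamma_1=\frac12(d\xi+\ii dJ\xi)$ satisfies condition (2) of Definition \ref{TE}. Condition (3) holds because $\gamma_1(V)\neq0$ everywhere.

By Theorem \ref{T3}, $\varphi_t^*\omega_t\to\psi^*\omega_E$ exponentially for some $\psi\in\mathbf G$. The maps $\varphi_t$ commute with $\psi$, so they are isometries of $\psi^*\omega_E$. Hence $\omega_t$ itself converges exponentially to $\psi^*\omega_E$.
\end{proof}

\begin{remark}
For a non-K\"ahler Bismut--Hermitian--Einstein threefold with $b_2>0$, the same proof works as soon as some transverse K\"ahler form is exact on $M$. Theorem \ref{T3} also covers all products of such threefolds, Hopf solitons and flat tori.
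\end{remark}

\end{document}
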